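\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\cZ{\mathcal{Z}}
\def\Leg{\mathsf{Leg}}
\def\Wr{\mathrm{W}}
\def\sG{\mathsf{G}}
\def\sT{\mathsf{T}}
\def\wt{\widetilde}

\begin{document}
\title{A Brill--Noether theorem for superminimal surfaces in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
Superminimal surfaces in the 4-sphere are the twistor projections of Legendrian curves in $\PP^3$. By a theorem of Bryant, every compact Riemann surface occurs. We determine the possible areas when the conformal structure is general.

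A general curve of genus $g\geq 4$ admits a Legendrian immersion of degree $d$, or equivalently a conformal superminimal immersion of area $4\pi d$, if and only if $d\geq 2g+3$. In all of these degrees, the space of Legendrian immersions is nonsingular of the expected dimension $2d-4g+4$, and the embeddings are dense.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Superminimal surfaces}\label{sup}
The twisted 1-form
$$\theta = x_0\,dx_3-x_3\,dx_0-x_1\,dx_2+x_2\,dx_1\ \in H^0(\PP^3,\Omega_{\PP^3}(2))$$
defines a contact structure on complex projective space $\PP^3$. The group
$$\sG=\mathrm{PSp}_4(\CC)$$
of projective transformations preserving $\theta$ up to scale has dimension 10. Let $C$ be a nonsingular projective curve of genus $g$. A morphism $f:C\rightarrow \PP^3$ is {\em Legendrian} if
$$f^*\theta=0\, .$$

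In suitable coordinates, the kernel of $\theta$ is the horizontal distribution of the twistor fibration
$$\PP^3\rightarrow S^4\, .$$
A Legendrian immersion of degree $d$ projects to a conformal minimal immersion of $C$ in the unit sphere $S^4$ of area $4\pi d$. The immersions obtained in this way, together with their antipodal images, are exactly the {\em superminimal} immersions \cite{Br82,Ca}.

Bryant \cite{Br82} proved that every curve admits a Legendrian embedding. Two questions follow: which degrees occur for a given curve, and how many Legendrian maps are there in each degree? Both are settled in genus 0. In positive genus, the questions were taken up by Chi and Mo \cite{Chi,CM}, who obtained partial answers in large degree. We answer both questions for a general curve of genus at least 4.

\subsection{The Brill--Noether bound}
Let
$$\Leg_d(C)\subset \mathrm{Mor}_d(C,\PP^3)$$
be the scheme of Legendrian maps of degree $d$ which are {\em birational onto their images}. The birationality condition removes the branched covers of rational Legendrian curves, which can move in families of excess dimension.

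Write $L=f^*\OO(1)$. The space of all maps has expected dimension $4d+3-3g$, and $f^*\theta$ lies in a vector space $H^0(C,\omega_C\otimes L^2)$ of dimension $2d+g-1$. The expected dimension of $\Leg_d(C)$ is therefore
$$2d-4g+4\, .$$
A Legendrian curve contained in a plane is a line \cite[Proposition 1]{Br19}. So $\sG$ acts freely on $\Leg_d(C)$ if $g>0$, and the role of the Brill--Noether number is played by
$$(2d-4g+4)-\dim \sG\, =\, 2\,(d-2g-3)\, .$$

In a statement about a fixed degree, a {\em general} curve is a point of a nonempty Zariski open set of $\cM_g$. In a statement about all degrees, we intersect these countably many open sets.

\begin{theorem}\label{main1}
Let $C$ be a general curve of genus $g\geq 2$. If $\Leg_d(C)$ is nonempty, then
$$d\geq 2g+3$$
and $\Leg_d(C)$ has pure dimension $2d-4g+4$. The embeddings are dense in $\Leg_d(C)$, and every immersion is a nonsingular point.
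\end{theorem}

\begin{theorem}\label{main2}
Let $C$ be a general curve of genus $g\geq 4$. Then $\Leg_d(C)$ is nonempty for every
$$d\geq 2g+3\, .$$
\end{theorem}

The two results give a sharp form of Bryant's theorem.

\begin{corollary}\label{area}
A general compact Riemann surface of genus $g\geq 4$ admits a conformal superminimal immersion in $S^4$ of area $4\pi d$ if and only if $d$ is an integer and $d\geq 2g+3$. The Legendrian lifts of the immersions of least area
$$4\pi(2g+3)$$
form finitely many $\sG$-orbits.
\end{corollary}

We do not treat the existence question in genus 2 and 3, and we make no claim about the number of components of $\Leg_d(C)$.

\subsection{Cuspidal curves}
Theorem \ref{main1} follows from a short deformation argument. Most of the paper concerns Theorem \ref{main2}, which is proven by degeneration to a rational curve $C_0$ with $g$ cusps.

The meaning of the equation $f^*\theta=0$ on $C_0$ must be chosen with care. If $f^*\theta$ is viewed as a section of $\omega_{C_0}\otimes L^2$, a cusp only forces a branch point on the normalization, and the solutions have excess dimension. We impose the equation instead in the sheaf of K\"ahler differentials,
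$$f^*\theta=0\ \in H^0(C_0,\Omega_{C_0}\otimes L^2)\, .$$
The torsion of $\Omega_{C_0}$ then supplies two further conditions at each cusp. These are computed in Section \ref{sing}. By the estimates of Section \ref{dims}, a component of solutions of the expected dimension on $C_0$ deforms to the general curve.

The conditions at the cusps are not Schubert conditions, so neither the existence nor the dimension of the solutions can be read from Schubert calculus. We construct the solutions by gluing rational Legendrian curves, called {\em blocks}, along points with matching ramification. The gluing is carried out in Section \ref{blocks}. Three explicit rigid blocks, found in Section \ref{examples}, suffice to reach degree $2g+3$ in every genus $g\geq 4$.

\subsection{Related work}
The earlier results closest to ours are the following.
\begin{enumerate}
\item[$\bullet$] In genus 0, nonlinear Legendrian curves exist in all degrees $d\geq 3$, and the moduli spaces have dimension $2d+4$ by Verdier \cite{Ve} and Loo \cite{Loo}. Fern\'andez \cite{Fe12} determined the dimension for harmonic 2-spheres in all even dimensional spheres.

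\vspace{6pt}
\item[$\bullet$] For an arbitrary curve of genus $g$ and large $d$, Chi and Mo \cite{CM} showed that the components of the space of branched superminimal immersions have dimension between $2d-4g+4$ and $2d-g+4$. Chi \cite{Chi} found a component of dimension $2d-4g+4$ in the degrees
$$d=8g+1+3k\, ,\ \ \ k\geq 0\, .$$
Existence in large degree for higher dimensional spheres is proven in \cite{Fe03}, and approximation theorems for Legendrian curves are proven in \cite{AFL}. These results apply to every curve. Ours require a general curve, but cover every degree and every component of birational maps.

\vspace{6pt}
\item[$\bullet$] Nonlinear rational Legendrian curves correspond to 4-dimensional self-dual spaces of polynomials. The loci with prescribed ramification are described by Lu, Mukhin, and Varchenko \cite{LMV}. The loci needed here are cut from theirs by one more equation at each cusp.
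\end{enumerate}

\vspace{4pt}
Several of our tools are borrowed. The description of Legendrian deformations by sections of $L^2$ is standard, see \cite{Me}, and our treatment of branched maps is modeled on Arbarello and Cornalba \cite{AC}. Cuspidal curves were brought into Brill--Noether theory by Eisenbud and Harris \cite{EH83}. The gluing of blocks combines the matching condition for limit linear series \cite{EH86} with Viro's patchworking \cite{Vi}. As in \cite{EH86} and \cite[Section 2]{FP}, smoothings are produced by comparing a lower bound for the dimension of a total space with an upper bound on the degenerate locus.

\section{Legendrian maps from cuspidal curves}\label{sing}

\subsection{Darboux charts}
Let $x_0,\ldots,x_3$ be any homogeneous coordinates in which $\theta$ has, up to scale, the form of Section \ref{sup}. On the open set $x_0\neq 0$, let
$$X=\frac{x_1}{x_0}\, ,\ \ \ Y=\frac{x_2}{x_0}\, ,\ \ \ \Phi=\frac{x_3}{x_0}\, ,\ \ \ Z=\frac{XY-\Phi}{2}\, .$$
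We call $(X,Y,Z)$ a {\em Darboux chart}. Since $\theta=-2x_0^2\,(dZ-YdX)$, the Legendrian condition takes either of the forms
\begin{equation}\label{leg}
dZ=Y dX\, ,\ \ \ \ \ \ d\Phi=XdY-YdX\, .
\end{equation}
We use the same letters for the pull-backs of these functions to a curve, and we write $Y_X=dY/dX$ and so on.

\begin{definition}
A morphism $f:C\rightarrow \PP^3$ from an integral, possibly singular, curve is {\em Legendrian} if $f^*\theta$ vanishes in $H^0(C,\Omega_C\otimes L^2)$, where $\Omega_C$ is the sheaf of K\"ahler differentials.
\end{definition}

As before, $\Leg_d(C)$ denotes the space of Legendrian maps of degree $d$ which are birational onto their images.

\subsection{Cusps}\label{cusps}
Let $f$ be a Legendrian map from a nonsingular curve, and let $z$ be a point of the curve with a local coordinate $t$. Fix a Darboux chart around $f(z)$ with $X''(z)\neq 0$. If also $X'(z)=0$, there is a local coordinate $\sigma$ for which
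$$X=X(z)+\sigma^2\, ,\ \ \ \ \ Y=\sum_{i\geq 0} y_i\,\sigma^i\, .$$
We then have
\begin{equation}\label{third}
Y_{XXX}\, =\, \frac{1}{8}\sum_{i\geq 0} i(i-2)(i-4)\,y_i\,\sigma^{i-6}\, .
\end{equation}
So $Y_{XXX}$ has a pole of order at most 5 at $z$, and is regular if and only if
$$y_1=y_3=y_5=0\, .$$

The curve with a {\em cusp} at $z$ is obtained by keeping only the functions whose derivative vanishes at $z$.

\begin{lemma}\label{cusp}
Suppose $X''(z)\neq 0$. Then $f$ descends to a Legendrian map from the curve with a cusp at $z$ if and only if $X'(z)=0$ and $Y_{XXX}$ is regular at $z$.
\end{lemma}

\begin{proof}
By \eqref{leg}, the morphism $f$ descends if and only if $X'(z)=0$ and $y_1=0$. We assume both. The completed local ring of the cusp is
$$R=\CC[[u,w]]/(w^2-u^3)\, ,\ \ \ \ u=\sigma^2\, ,\ \ w=\sigma^3\, ,$$
and the completed module of K\"ahler differentials is
$$\widehat{\Omega}=\big(R\,du\oplus R\,dw\big)\,\big/\,R\cdot(2w\,dw-3u^2du)\, .$$
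Let $\tau=2u\,dw-3w\,du$. Assign weights 2 and 3 to $u$ and $w$. The multiples of the relation involve only the weights $6,8,9,\ldots$, while $\tau$ and $u\tau$ have weights 5 and 7. Hence $\tau$ and $u\tau$ are linearly independent in $\widehat{\Omega}$. On the other hand,
$$u^2\tau=w\,(2w\,dw-3u^2du)=0\, .$$

We compute $dZ-YdX$ in $\widehat{\Omega}$ term by term. The even parts of $Y$ and $Z$ are power series in $u$ and contribute 0. The term $\sigma^{2k+3}=u^kw$ of $Y$ corresponds to the term $\frac{2}{2k+5}\,u^{k+1}w$ of $Z$, and
$$d\Big(\frac{2}{2k+5}\,u^{k+1}w\Big)-u^kw\,du\, =\, \frac{u^k\tau}{2k+5}\, .$$
We conclude
$$dZ-YdX\, =\, \frac{y_3}{5}\,\tau+\frac{y_5}{7}\,u\tau\ \in\ \widehat{\Omega}\, ,$$
which vanishes exactly when $y_3=y_5=0$.
\end{proof}

In particular, the two conditions of Lemma \ref{cusp} hold in one Darboux chart with $X''(z)\neq 0$ if and only if they hold in all such charts.

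\begin{definition}\label{adm}
The point $z$ is an {\em admissible branch point} of $f$ if, in some Darboux chart around $f(z)$,
\begin{enumerate}
\item[$\bullet$] $dX$ has a simple zero at $z$,
\item[$\bullet$] $Y_{XXX}$ is regular at $z$ with nonzero derivative.
\end{enumerate}
\end{definition}

By \eqref{third}, the derivative is nonzero if and only if $y_7\neq 0$, which is an open condition. Among the Legendrian maps close to one with an admissible branch point at $z$, admissibility at $z$ is therefore expressed by the {\em four equations}
\begin{equation}\label{four}
X'(z)=y_1=y_3=y_5=0\, .
\end{equation}
Here, we keep the chart fixed and define the $y_i$ for all nearby maps by using $X-X'(z)\,(t-t(z))$ in place of $X$. The equations \eqref{four} are then holomorphic in a finite jet of the map at $z$.

\section{Dimension estimates}\label{dims}

\subsection{Estimates from below}
Let $\cC\rightarrow B$ be a flat projective family of integral local complete intersection curves of arithmetic genus $g$ over a nonsingular variety. The spaces $\Leg_d(C_b)$ are the fibers of a relative moduli space
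$$\Leg_d(\cC/B)\rightarrow B\, .$$
Birationality onto the image is an open condition in families: it holds exactly when the cokernel of $\OO_{\PP^3}\rightarrow f_*\OO_C$ has finite support.

\begin{proposition}\label{below}
Let $d\geq 2g+3$. Let $C$ be a fiber which is nonsingular or has only cusps, and let $f\in \Leg_d(C)$. Every irreducible component of $\Leg_d(\cC/B)$ through $f$ has dimension at least
$$\dim B+2d-4g+4\, .$$
\end{proposition}

\begin{proof}
Since $d>2g-2$, we have $H^1(C,L)=0$. By the Euler sequence, $H^1(C,f^*T_{\PP^3})=0$. The relative space of all morphisms to $\PP^3$ is therefore smooth over $B$ at $f$ of relative dimension $4d+3-3g$.

Embed $\cC$ in $\PP^r\times B$ with ideal $\mathcal{I}$. The sheaf $\Omega_{\cC/B}$ is the cokernel of the map of vector bundles
$$\mathcal{I}/\mathcal{I}^2\rightarrow \Omega_{\PP^r}|_{\cC}\, .$$
The map is injective on every fiber since the fibers are reduced. Hence $\Omega_{\cC/B}$ is flat over $B$. By adjunction and Riemann--Roch,
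$$\chi(C,\Omega_C\otimes L^2)=\chi(C,\omega_C\otimes L^2)=2d+g-1\, .$$
Let $\nu:\wt{C}\rightarrow C$ be the normalization, with points $z_1,\ldots,z_k$ over the cusps. The quotient of $\Omega_C$ by its torsion is $\nu_*\,\omega_{\wt{C}}(-\sum z_i)$. Since $2d>g\geq k$, we find
$$H^1(C,\Omega_C\otimes L^2)=0\, .$$

By cohomology and base change, the spaces $H^0(\Omega\otimes L^2)$ form a vector bundle of rank $2d+g-1$ on a neighborhood of $f$ in the relative space of morphisms. The pull-back of $\theta$ is a section with zero locus $\Leg_d(\cC/B)$. The bound follows.
\end{proof}

\subsection{Hamiltonians}\label{ham}
Let $f:C\rightarrow \PP^3$ be a Legendrian map from a nonsingular curve. Consider a first order Legendrian deformation of the pair $(C,f)$. After locally trivializing the deformation of $C$, we obtain a local section $\dot{f}$ of $f^*T_{\PP^3}$. A change of trivialization alters $\dot{f}$ by a vector field tangent to the curve. So the {\em Hamiltonian}
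$$H=\theta(\dot{f})\ \in H^0(C,L^2)$$
is well defined.

In a Darboux chart, $H=-2x_0^2\,h$ with $h=\dot{Z}-Y\dot{X}$. The derivative of \eqref{leg} along the deformation is $d\dot{Z}=\dot{Y}dX+Yd\dot{X}$. Therefore,
\begin{equation}\label{dh}
dh=\dot{Y}\,dX-\dot{X}\,dY\, .
\end{equation}

\begin{lemma}\label{imm}
If $f$ is an immersion, a first order Legendrian deformation of $(C,f)$ is determined up to isomorphism by its Hamiltonian.
\end{lemma}

\begin{proof}
A first order deformation of an immersion is determined up to isomorphism by the normal component of $\dot{f}$. Suppose $H=0$. Since $dZ=YdX$, the forms $dX$ and $dY$ have no common zero. By \eqref{dh}, we have
$$(\dot{X},\dot{Y})=\xi\cdot(X',Y')$$
for a holomorphic function $\xi$. Then $\dot{Z}=Y\dot{X}=\xi Z'$, so the normal component of $\dot{f}$ vanishes.
\end{proof}

\subsection{Estimates from above}\label{efa}
Let $g\geq 2$. Let $\cC\rightarrow B$ be a family of nonsingular curves for which $B$ is irreducible and \'etale over the stack $\cM_g$.

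\begin{proposition}\label{above}
Let $\cZ\subset \Leg_d(\cC/B)$ be an irreducible component with the reduced structure. At a general point $(C,f)\in\cZ$, the Hamiltonian defines an injection
$$T_{(C,f)}\cZ\ \rightarrow\ H^0(C,L^2)\, .$$
\end{proposition}

\begin{proof}
On a dense open set, $\cZ$ is nonsingular and the Hamiltonian is a map of vector bundles of constant rank. Suppose the kernel is nonzero. By integrating a local holomorphic vector field in the kernel, we obtain a nonconstant disk $\Delta\rightarrow \cZ$. Let
$$F:\cC_\Delta\rightarrow \PP^3$$
be the corresponding family of maps. The form $F^*\theta$ vanishes along the fibers since the maps are Legendrian, and vanishes in the transverse direction since the Hamiltonian is zero.

Hence $F$ pulls back both $dZ-YdX$ and $dX\wedge dY$ to zero, so $F$ has rank at most 1. Near a point where the central map is an immersion, $F$ then factors through an arc. The images of the nearby fibers are irreducible curves which share an arc, and so coincide. All the maps are birational onto the common image. The fibers are therefore isomorphic, and $\Delta\rightarrow B$ is constant. The maps differ by elements of the finite group $\mathrm{Aut}(C)$. So $\Delta\rightarrow\cZ$ is constant, a contradiction.
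\end{proof}

\section{Blocks}\label{blocks}

\subsection{Definitions}\label{defs}
An {\em exponent} is a vector of integers $a=(a_0,a_1,a_2,a_3)$ satisfying
$$a_0<a_1<a_2<a_3\, ,\ \ \ \ \ a_0+a_3=a_1+a_2\, .$$
We write $|a|=a_0+a_3$. The {\em type} of $a$ is the pair
$$(a_1-a_0\, ,\ a_2-a_0)\, ,$$
which determines $a$ up to a common shift of the entries. An unramified point of a Legendrian curve has type $(1,2)$. Let $\Wr(p,q)=pq'-p'q$ denote the Wronskian.

\begin{definition}\label{block}
Let $a$ and $b$ be exponents. A {\em block} from $a$ to $b$ consists of distinct points $z_1,\ldots,z_k\in \CC^*$ and Laurent polynomials
$$s=(s_0,s_1,s_2,s_3)\, ,$$
where $s_j$ has lowest power exactly $t^{a_j}$ and highest power exactly $t^{b_j}$, satisfying the following properties:
\begin{enumerate}
\item[(i)] $\Wr(s_0,s_3)=\Wr(s_1,s_2)$,
\item[(ii)] the $s_j$ have no common zero in $\CC^*$, and the map $[s]$ to $\PP^3$ is an immersion on $\CC^*\setminus\{z_1,\ldots,z_k\}$,
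\item[(iii)] each $z_i$ is an admissible branch point of $[s]$.
\end{enumerate}
The {\em length} of the block is $n=|b|-|a|$, and the {\em excess} is
$$e=n-4k\, .$$
\end{definition}

Property (i) says that $[s]$ is Legendrian. Let $\Sigma$ be the space of all blocks with the same exponents and the same points $z_i$ as $s$. The quadruples whose powers of $t$ lie in the ranges $[a_j,b_j]$ form a vector space of dimension $2n+4$. Property (i) consists of $n+1$ equations, and property (iii) consists near $s$ of the $4k$ equations \eqref{four}.

Property (ii) holds automatically for the solutions near $s$. Indeed, a common zero of the $s_j$ is a zero of $s_0$, and a branch point is a zero of $\Wr(s_0,s_3)$. The extreme coefficients of both Laurent polynomials are nonzero, so the zeros stay in a compact subset of $\CC^*$ under perturbation. A new branch point could then only appear near some $z_i$. But there $dX$ has a single zero, which is $z_i$ by \eqref{four}. We conclude
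$$\dim_s\Sigma\ \geq\ e+3\, .$$
The block $s$ is {\em regular} if equality holds.

The 3-dimensional torus
$$\sT=\big\{\,(\lambda_0,\lambda_1,\lambda_2,\lambda_3)\in(\CC^*)^4\ \big|\ \lambda_0\lambda_3=\lambda_1\lambda_2\,\big\}$$
acts freely on $\Sigma$ by scaling the $s_j$. The orbit of $s$ is determined by the span
$$V=\langle s_0,s_1,s_2,s_3\rangle\, ,$$
since $s_j$ spans the space of elements of $V$ with powers in $[a_j,b_j]$. A block of excess 0 is therefore regular if and only if all nearby blocks in $\Sigma$ have the same span.

Multiplication of $s$ by a power of $t$ shifts both exponents and changes nothing else. The {\em reverse} of $s$ is the block
$$\overline{s}_j(t)=s_{3-j}(1/t)$$
with points $1/z_i$. Reversal exchanges the two types and preserves the excess and regularity.

\subsection{Normal forms}
Let $f:\PP^1\rightarrow \PP^3$ be a Legendrian map given by four linearly independent polynomials $f_0,\ldots,f_3$ with span $V$. Let
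$$b_0<b_1<b_2<b_3$$
be the degrees of the nonzero elements of $V$, and let $V_j\subset V$ be the subspace of polynomials of degree at most $b_j$. We say $f$ is in {\em general position} if the orders of vanishing of $V_j$ at $t=0$ are $0,\ldots,j$ for every $j$. Since the Wronskian of $V_j$ is nonzero, general position is achieved by a general translation of $t$.

\begin{lemma}\label{normal}
If $f$ is in general position, $V$ has a basis $s$ satisfying property \textup{(i)} in which $s_j$ has order $j$ at $0$ and degree $b_j$. The Legendrian maps with span $V$ form the single orbit $\sG\cdot[s]$.
\end{lemma}

\begin{proof}
Choose $s_j\in V_j$ of order $j$ at $0$. Since $s_j\notin V_{j-1}$, the degree of $s_j$ is $b_j$. For $i<j$, the Wronskian $\Wr(s_i,s_j)$ has order $i+j-1$ and degree $b_i+b_j-1$. Consider a linear relation
$$\sum_{i<j}\gamma_{ij}\,\Wr(s_i,s_j)=0\, .$$
The orders force $\gamma_{01}=\gamma_{02}=0$, and the degrees force $\gamma_{23}=\gamma_{13}=0$. So the kernel of $\Wr$ on $\wedge^2V$ has dimension at most 1 and lies in the span of $s_0\wedge s_3$ and $s_1\wedge s_2$.

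The kernel contains the nondegenerate bivector $f_0\wedge f_3-f_1\wedge f_2$. After scaling the $s_j$, we may assume
$$f_0\wedge f_3-f_1\wedge f_2\, =\, s_0\wedge s_3-s_1\wedge s_2\, .$$
Then $s$ satisfies (i). A basis of $V$ defines a Legendrian map exactly when the associated bivector spans the kernel, which proves the second claim.
\end{proof}

\begin{proposition}\label{tocusp}
Let $s$ be a block with $g$ points and excess $e$ whose exponents are both of type $(1,2)$. Let $C_0$ be the rational curve with cusps at $z_1,\ldots,z_g$. Then $[s]$ defines a point
$$f\in \Leg_d(C_0)\, ,\ \ \ \ \ d=2g+3+\frac{e}{2}\, ,$$
and $\dim_f\Leg_d(C_0)=\dim_s\Sigma+7$. In particular, $s$ is regular if and only if
$$\dim_f\Leg_d(C_0)=2d-4g+4\, .$$
\end{proposition}

\begin{proof}
After a shift, the exponents are $(0,1,2,3)$ and $(d-3,d-2,d-1,d)$, where $d$ is the degree of $[s]$. The length is $2d-6=4g+e$. By Lemma \ref{cusp}, $[s]$ descends to a Legendrian map $f$ from $C_0$.

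Suppose $[s]$ factors through a map $\phi:\PP^1\rightarrow\PP^1$ of degree at least 2. The map $[s]$ is an immersion at $0$ and $\infty$, so by (ii) a ramification point of $\phi$ must be one of the $z_i$. There, $X=X(z_i)+\sigma^2$. The ramification index of $\phi$ is therefore 2, with local involution $\sigma\mapsto-\sigma$. Since $y_7\neq 0$, the function $Y$ is not invariant, a contradiction. So $f$ is birational onto its image.

Every map in $\Leg_d(C_0)$ near $f$ is in general position with the same degrees $b_j$. By Lemmas \ref{cusp} and \ref{normal}, passing to the span identifies the $\sG$-orbits near $f$ with the $\sT$-orbits in $\Sigma$ near $s$. Both actions are free, and $\dim\sG-\dim\sT=7$.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{glue}
Let $s$ be a regular block from $a$ to $b$ with $k$ points and excess $e$. Let $\wt{s}$ be a regular block from $b$ to $c$ with $\wt{k}$ points and excess $\wt{e}$. Then there exists a regular block from $a$ to $c$ with $k+\wt{k}$ points and excess $e+\wt{e}$.
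\end{proposition}

\begin{proof}
Let $n$ and $\wt{n}$ be the lengths, and let $\Sigma$ and $\wt{\Sigma}$ be the two spaces of blocks. Let $\beta_j$ be the coefficient of $t^{b_j}$ in $s_j$. The top coefficient of (i) is
\begin{equation}\label{quad}
(b_3-b_0)\,\beta_0\beta_3\, =\, (b_2-b_1)\,\beta_1\beta_2\, .
\end{equation}
The bottom coefficient of (i) for $\wt{s}$ is the same equation for the coefficients of $t^{b_j}$ in $\wt{s}_j$. The torus $\sT$ acts simply transitively on the solutions of \eqref{quad} in $(\CC^*)^4$. We may therefore assume that $s_j$ and $\wt{s}_j$ have the same coefficient of $t^{b_j}$.

Let $\mathcal{A}$ be the vector space of pairs $(v,\wt{v})$ of quadruples, where $v_j$ has powers in $[a_j,b_j]$, $\wt{v}_j$ has powers in $[b_j,c_j]$, and the two share a coefficient $\beta_j$ of $t^{b_j}$. We have
$$\dim\mathcal{A}=2(n+\wt{n})+4\, .$$
For $(v,\wt{v},\epsilon)\in\mathcal{A}\times\CC$, define
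\begin{eqnarray*}
v_j^\epsilon(t)&=&v_j(t)+\epsilon^{-b_j}\,\wt{v}_j(\epsilon t)-\beta_jt^{b_j}\, ,\\
\wt{v}_j^{\,\epsilon}(t)&=&\wt{v}_j(t)+\epsilon^{b_j}\,v_j(t/\epsilon)-\beta_jt^{b_j}\, .
\end{eqnarray*}
Both expressions are polynomial in $\epsilon$, and they reduce to $v_j$ and $\wt{v}_j$ at $\epsilon=0$. For fixed $\epsilon\neq 0$, the map $(v,\wt{v})\mapsto v^\epsilon$ is an isomorphism from $\mathcal{A}$ to the space of quadruples with powers in the ranges $[a_j,c_j]$, and
\begin{equation}\label{resc}
\wt{v}_j^{\,\epsilon}(t)=\epsilon^{b_j}\,v_j^\epsilon(t/\epsilon)\, .
\end{equation}
The rescaling $(\epsilon^{b_j})$ lies in $\sT$ since $b$ is an exponent.

For a quadruple $p$, let $E_m(p)$ be the coefficient of $t^{m-1}$ in the difference $\Wr(p_0,p_3)-\Wr(p_1,p_2)$. By \eqref{resc},
\begin{equation}\label{coef}
E_m(\wt{v}^{\,\epsilon})=\epsilon^{|b|-m}\,E_m(v^\epsilon)\ \ \ \text{for}\ \epsilon\neq 0\, .
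\end{equation}
In a neighborhood of $(s,\wt{s},0)$, we define $\mathcal{S}\subset\mathcal{A}\times\CC$ by the following holomorphic equations:
\begin{enumerate}
\item[$\bullet$] $E_m(v^\epsilon)=0$ for $|a|\leq m\leq|b|$,
\item[$\bullet$] $E_m(\wt{v}^{\,\epsilon})=0$ for $|b|<m\leq|c|$,
\item[$\bullet$] the equations \eqref{four} for $v^\epsilon$ at the points $z_i$ of $s$,
\item[$\bullet$] the equations \eqref{four} for $\wt{v}^{\,\epsilon}$ at the points $\wt{z}_i$ of $\wt{s}$.
\end{enumerate}
There are $n+\wt{n}+1+4(k+\wt{k})$ equations, so
\begin{equation}\label{low}
\dim_{(s,\wt{s},0)}\mathcal{S}\ \geq\ e+\wt{e}+4\, .
\end{equation}

At $\epsilon=0$, the omitted equation $E_{|b|}(\wt{v})=0$ coincides with $E_{|b|}(v)=0$, as both are \eqref{quad}. The fiber of $\mathcal{S}$ over $\epsilon=0$ is thus the locus in $\Sigma\times\wt{\Sigma}$ where the coefficients $\beta_j$ agree. The locus is a slice for the action of $\sT$ on the second factor. By the regularity of $s$ and $\wt{s}$, the fiber has dimension
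$$(e+3)+(\wt{e}+3)-3\, =\, e+\wt{e}+3\, .$$
By \eqref{low}, $\mathcal{S}$ contains points $(v,\wt{v},\epsilon)$ with $\epsilon\neq 0$ arbitrarily close to $(s,\wt{s},0)$. By semicontinuity, the fiber of $\mathcal{S}\rightarrow\CC$ has dimension at most $e+\wt{e}+3$ at such a point.

We claim that $v^\epsilon$ is a block from $a$ to $c$ with points $z_i$ and $\wt{z}_i/\epsilon$. The extreme coefficients are nonzero, and the points are distinct for small $\epsilon$. Property (i) follows from \eqref{coef}, and property (iii) follows from \eqref{resc}.

To check (ii), consider $\Wr(v_0^\epsilon,v_3^\epsilon)$, which has $n+\wt{n}$ zeros in $\CC^*$. Since $v^\epsilon$ is close to $s$ on compact subsets of $\CC^*$, there are $n$ zeros close to those of $\Wr(s_0,s_3)$. Since $\wt{v}^{\,\epsilon}$ is close to $\wt{s}$, the other $\wt{n}$ zeros, after multiplication by $\epsilon$, are close to those of $\Wr(\wt{s}_0,\wt{s}_3)$. The zeros of $v_0^\epsilon$ are accounted for in the same way. A failure of (ii) would therefore occur for $v^\epsilon$ or for $\wt{v}^{\,\epsilon}$ within a fixed compact subset of $\CC^*$. As in Section \ref{defs}, such a failure is excluded by property (ii) for $s$ and $\wt{s}$ and by \eqref{four}.

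The space of blocks near $v^\epsilon$ with the same points is the fiber of $\mathcal{S}$ over $\epsilon$. The bound on the fiber dimension shows that $v^\epsilon$ is regular.
\end{proof}

Since exponents can be shifted, Proposition \ref{glue} applies whenever the final {\em type} of $s$ equals the initial type of $\wt{s}$.

\section{Regular blocks}\label{examples}

\subsection{The list}
\begin{proposition}\label{list}
There exist regular blocks with the following invariants, where $m\geq 0$ is arbitrary.

\vspace{6pt}
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & \textup{initial type} & \textup{final type} & \textup{points} & \textup{excess}\\
\hline
$\mathsf{P}$ & $(1,2)$ & $(4,7)$ & $2$ & $0$\\
$\mathsf{Q}$ & $(1,2)$ & $(1,8)$ & $2$ & $0$\\
$\mathsf{U}$ & $(1,8)$ & $(4,7)$ & $1$ & $0$\\
$\mathsf{D}_m$ & $(1,2)$ & $(1,2)$ & $0$ & $2m$\\
\hline
\end{tabular}
\end{center}
\end{proposition}

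\vspace{6pt}
The proof occupies the rest of Section \ref{examples}. We specify each curve by two functions $X$ and $Y$, and we define $\Phi$ by \eqref{leg}. The span $\langle 1,X,Y,\Phi\rangle$ depends only on $\langle 1,X,Y\rangle$. In the first three cases, $Y_{XXX}$ is a monomial. To prove regularity, we use that $Y$ is determined by $X$ and $Y_{XXX}$ up to a quadratic polynomial in $X$.

\subsection{The block $\mathsf{P}$}
Let
$$X=t^4-2t^2\, ,\ \ \ \ \ Y=t^7-7t^5+7t^3+7t\, .$$
Then $X'=4t(t^2-1)$ and
$$Y_X=\frac{7}{4}\Big(t^3-4t-\frac{1}{t}\Big)\, ,\ \ \ Y_{XX}=\frac{7}{16}\Big(\frac{3}{t}-\frac{1}{t^3}\Big)\, ,\ \ \ Y_{XXX}=-\frac{21}{64\,t^5}\, .$$
The points $t=\pm1$ are admissible branch points. Since $Y'(0)\neq 0$, there are no other branch points in $\CC$. The polynomials $1,X,Y,\Phi$ have degrees $0,4,7,11$. After a general translation, Lemma \ref{normal} yields a block $\mathsf{P}$ from $(0,1,2,3)$ to $(0,4,7,11)$ with 2 points and length 8.

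Let $s$ be a nearby block with the same points, written in the coordinate $t$ before translation. The polynomial $s_0$ is constant. We now let $X=s_1/s_0$ and $Y=s_2/s_0$, which have degrees 4 and 7. After scaling $X$,
$$X'=(t^2-1)(t-\alpha)$$
with $\alpha$ close to 0. By Lemma \ref{cusp} and \eqref{third}, the only pole of $Y_{XXX}$ in $\CC$ is at $\alpha$ and has order at most 5. At infinity, $Y_{XXX}=O(t^{-5})$. So $Y_{XXX}$ is a constant multiple of $(t-\alpha)^{-5}$. The multiple is nonzero since $Y$ is not a polynomial in $X$.

The form
$$(X-X(\alpha))\,Y_{XXX}\,dX\, =\, d\big((X-X(\alpha))\,Y_{XX}-Y_X\big)$$
has no residues. In the coordinate $x=t-\alpha$,
\begin{eqnarray*}
X'&=&(\alpha^2-1)\,x+2\alpha\, x^2+\ldots\, ,\\
X-X(\alpha)&=&\frac{\alpha^2-1}{2}\,x^2+\frac{2\alpha}{3}\,x^3+\ldots\, .
\end{eqnarray*}
The residue of $(X-X(\alpha))\,x^{-5}\,dX$ at $x=0$ is $\frac{5}{3}\,\alpha(\alpha^2-1)$. Hence $\alpha=0$. Now $Y$ is determined up to scale and a quadratic polynomial in $X$, and the term $X^2$ is excluded by degree. So the span of $s$ is unchanged, and $\mathsf{P}$ is regular.

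\subsection{The block $\mathsf{Q}$}
Let
$$X=t+\frac{1}{t}\, ,\ \ \ \ \ Y=t^8-6t^6+14t^4-14t^2\, .$$
Then $X'=(t^2-1)/t^2$ and
$$Y_X=8t^7-28t^5+28t^3\, ,\ \ \ Y_{XX}=56t^6-84t^4\, ,\ \ \ Y_{XXX}=336\,t^5\, .$$
Since $t^2$ divides $Y$, the function $\Phi$ is a polynomial of degree 9. The polynomials $t,tX,tY,t\Phi$ have degrees $1,2,9,10$ and no common zero. They define an immersion at $t=0$, and the only branch points in $\CC$ are the admissible points $t=\pm1$. After a general translation, we obtain a block $\mathsf{Q}$ from $(0,1,2,3)$ to $(1,2,9,10)$ with 2 points and length 8.

For a nearby block $s$ with the same points, $X=s_1/s_0$ is a rational function of degree 2 with a simple pole at infinity and critical points $\pm1$. Hence $s_0$ is a multiple of $t$, and $X=t+1/t$ up to an affine transformation. After subtracting a linear polynomial in $X$, the function $Y=s_2/s_0$ is a polynomial of degree 8 vanishing at 0. Since $YdX$ is exact, the coefficient of $t$ in $Y$ also vanishes.

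The operator $d/dX$ raises the order at 0 by at least 1 and lowers the degree at infinity by at least 1. So $Y_{XXX}=O(t^5)$ both at 0 and at infinity. By Lemma \ref{cusp}, $Y_{XXX}$ has no poles in $\CC^*$ and is therefore a multiple of $t^5$. The term $X^2$ is excluded from $Y$ by the double pole at 0. So the span of $s$ is unchanged, and $\mathsf{Q}$ is regular.

\subsection{The block $\mathsf{U}$}
Let
$$X=8t^{-7}-7t^{-8}\, ,\ \ \ \ \ Y=17t^4-74t^3+121t^2-88t\, .$$
Then $X'=-56\,t^{-9}(t-1)$ and
$$Y_X=-\frac{34t^{11}-77t^{10}+44t^9}{28}\, ,\ \ \ \ \ Y_{XX}=\frac{11}{784}\,\big(17t^{18}-18t^{17}\big)\, .$$
So $Y_{XXX}$ is a nonzero multiple of $t^{25}$. The point $t=1$ is admissible and is the only branch point in $\CC^*$.

The powers of $t$ in $XY'-YX'$ range exactly from $-8$ to $-4$. Let $\Phi$ be the primitive without constant term. Then
$$\mathsf{U}=t^8\cdot(X,\,-\Phi,\,1,\,Y)$$
satisfies (i), and $(s_2,s_0,s_3,-s_1)$ defines a Darboux chart with coordinates $X$ and $Y$. We obtain a block from $(0,1,8,9)$ to $(1,5,8,12)$ with 1 point and length 4.

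For a nearby block $s$ with the same point, $s_2$ is a multiple of $t^8$. The function $X=s_0/s_2$ lies in $\langle t^{-8},t^{-7}\rangle$ and is determined up to scale by $X'(1)=0$. The function $Y=s_3/s_2$ lies in $\langle t,t^2,t^3,t^4\rangle$. The operator $d/dX$ raises the order at 0 by at least 8 and raises the degree at infinity by at most 7. So $Y_{XXX}=O(t^{25})$ both at 0 and at infinity. By Lemma \ref{cusp}, $Y_{XXX}$ is a multiple of $t^{25}$. No nonzero polynomial in $X$ lies in $\langle t,t^2,t^3,t^4\rangle$, so $Y$ is determined up to scale. Hence $\mathsf{U}$ is regular.

\subsection{The blocks $\mathsf{D}_m$}
Let $X=t$ and $Y=t^{m+2}$. The span
$$\langle 1,X,Y,\Phi\rangle=\langle 1,\,t,\,t^{m+2},\,t^{m+3}\rangle$$
defines a Legendrian embedding $f:\PP^1\rightarrow\PP^3$ of degree $d=m+3$. After a general change of coordinate on $\PP^1$, Lemma \ref{normal} yields a block $\mathsf{D}_m$ with both types $(1,2)$, no points, and length $2m$. By Lemma \ref{imm},
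$$\dim_f\Leg_d(\PP^1)\ \leq\ h^0(\PP^1,\OO(2d))+h^0(\PP^1,T_{\PP^1})\, =\, 2d+4\, .$$
By Proposition \ref{tocusp}, the space of blocks has dimension at most $2m+3$ at $\mathsf{D}_m$. So $\mathsf{D}_m$ is regular, and Proposition \ref{list} is proven. \qed

\section{Theorems \ref{main1} and \ref{main2}}

\subsection{Proof of Theorem \ref{main1}}
Let $\cC\rightarrow B$ be as in Section \ref{efa}. After shrinking $B$, every irreducible component $\cZ$ of $\Leg_d(\cC/B)$ dominates $B$. The connected group $\sG$ acts freely on the fibers of $\cZ\rightarrow B$. By Proposition \ref{above}, at a general point $(C,f)\in\cZ$,
$$3g-3+10\ \leq\ \dim\cZ\ \leq\ h^0(C,L^2)\, .$$
A special line bundle has at most $g$ independent sections, so $L^2$ is nonspecial. We obtain
$$3g+7\ \leq\ \dim\cZ\ \leq\ 2d+1-g\, ,$$
and hence $d\geq 2g+3$. Proposition \ref{below} now applies and gives
$$\dim\cZ=2d+1-g\, .$$
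The general fiber of $\cZ\rightarrow B$ therefore has pure dimension $2d-4g+4$.

At a general point of $\cZ$, the injection of Proposition \ref{above} is an isomorphism: every section of $L^2$ is the Hamiltonian of a tangent vector to $\cZ$. Suppose the general map $f$ is not an embedding. There are two cases.
\begin{enumerate}
\item[$\bullet$] If $f$ has a branch point $z$, then $dh(z)=0$ for every Hamiltonian by \eqref{dh}.
\item[$\bullet$] If $f(x)=f(y)$ with $x\neq y$, then near a general point of $\cZ$ the pair $(x,y)$ can be chosen to vary holomorphically. Evaluating $dZ-YdX$ on the velocity of the common image, we find $h(x)=h(y)$ for every Hamiltonian.
\end{enumerate}
Both are impossible since $L^2$ has degree at least $2g+1$ and is very ample. So the embeddings are dense in $\cZ$, and hence in the general fiber.

By Lemma \ref{imm}, the Zariski tangent space of $\Leg_d(\cC/B)$ at an immersion has dimension at most $2d+1-g$. The open set of immersions is therefore nonsingular. By generic smoothness, the same holds in the general fiber. \qed

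\subsection{Proof of Theorem \ref{main2}}
Let $g\geq 4$ and $d=2g+3+m$ with $m\geq 0$. Consider the sequence of regular blocks
\begin{eqnarray*}
\mathsf{D}_m\, ,\ \ \mathsf{P}\, ,\ \ \big(\overline{\mathsf{U}},\mathsf{U}\big)^{\frac{g-4}{2}}\, ,\ \ \overline{\mathsf{P}}& &\text{if $g$ is even}\, ,\\
\mathsf{D}_m\, ,\ \ \mathsf{P}\, ,\ \ \big(\overline{\mathsf{U}},\mathsf{U}\big)^{\frac{g-5}{2}}\, ,\ \ \overline{\mathsf{U}}\, ,\ \ \overline{\mathsf{Q}}& &\text{if $g$ is odd}\, ,
\end{eqnarray*}
where the bar denotes reversal and the power denotes repetition. By Proposition \ref{list}, the types of consecutive blocks match. The sequence starts and ends with type $(1,2)$, has $g$ points in total, and has total excess $2m$.

Repeated application of Proposition \ref{glue} produces a single regular block with these invariants. By Proposition \ref{tocusp}, we obtain a rational curve $C_0$ with $g$ cusps and a map $f\in\Leg_d(C_0)$ satisfying
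\begin{equation}\label{fib}
\dim_f\Leg_d(C_0)=2d-4g+4\, .
\end{equation}

Let $\cC\rightarrow B$ be an algebraic versal deformation of $C_0$. Since $C_0$ is an integral curve with only cusps, we may take $B$ nonsingular and irreducible and all the fibers to be integral local complete intersections. The nonsingular fibers fill a dense subset of $\cM_g$.

Let $\cZ$ be an irreducible component of $\Leg_d(\cC/B)$ through $f$. By Proposition \ref{below},
$$\dim\cZ\ \geq\ \dim B+2d-4g+4\, .$$
By \eqref{fib}, the fiber of $\cZ\rightarrow B$ has dimension at most $2d-4g+4$ at $f$. Hence $\cZ$ dominates $B$, and $\Leg_d(C)$ is nonempty for a general curve $C$ of genus $g$. \qed

\subsection{Proof of Corollary \ref{area}}
By the twistor correspondence of Section \ref{sup}, $C$ admits a conformal superminimal immersion of area $4\pi d$ if and only if $C$ admits a Legendrian immersion of degree $d$. An immersion of $C$ is \'etale over the normalization of the image. The nontrivial \'etale covers of genus $g$ of curves of genus $g'$ depend on $3g'-3<3g-3$ moduli. So every Legendrian immersion of a general curve is birational onto its image and lies in $\Leg_d(C)$.

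The first claim now follows from Theorems \ref{main1} and \ref{main2}. For $d=2g+3$, the scheme $\Leg_d(C)$ is of finite type and pure dimension 10, and $\sG$ acts freely. There are therefore only finitely many orbits. \qed

\end{document}
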